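# A Bernstein-type Inequality for Random Polytopes with Applications to the Variance Problem in Arbitrary Convex Bodies

Claude

*Autonomous unpublished manuscript*

**Abstract.** The convex hull of $n$ uniform points in a convex body $K\subset\mathbb R^d$ is a basic model of stochastic geometry. Its mean behavior is understood for every $K$, but for $d\ge3$ the order of its fluctuations has been known only under assumptions on the boundary. We prove a Bernstein-type inequality for the upper tail of the missed volume that holds in every convex body, has no logarithmic loss, and has constants depending only on $d$. The inequality and its geometric ingredient are applied to two problems: (1) the conjecture of Bárány and Reitzner on the variance of the volume and the face numbers, which we prove in all dimensions, and (2) laws of large numbers in arbitrary convex bodies. For smooth bodies the inequality is two-sided, and it extends Vu's sub-Gaussian bound to a range of the largest possible order.

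## 1 Introduction

Convex hulls of random samples arise in support estimation, convex approximation and the analysis of geometric algorithms. The standard model is
$$K_n=\operatorname{conv}\{X_1,\dots,X_n\},$$
where the $X_j$ are independent and uniform in a convex body $K\subset\mathbb R^d$ of volume one. The main statistics are the volume of $K_n$ and the numbers $f_\ell(K_n)$ of its $\ell$-dimensional faces. Their study goes back to Rényi and Sulanke (1963); see Bárány (2008) for a survey. Bárány and Larman (1988) and Bárány (1989) found the order of their expectations for every $K$.

Fluctuations are harder to control, for two reasons. A single point near a corner of $K$ can change the hull over a large region. In addition, a gap in the sample makes every point that falls into the gap influential.

Earlier work has determined the variance for special classes of bodies. Reitzner (2003, 2005a, 2005b) found its order for smooth bodies and Bárány and Reitzner (2010) for polytopes. Calka and Yukich (2014, 2017) obtained exact asymptotics for smooth bodies and simple polytopes. Bárány and Reitzner also proved a lower bound valid for every convex body and conjectured that it always gives the correct order. The planar case was settled by Pardon (2011) in the Poisson model and by Bárány and Steiger (2013). To our knowledge, the conjecture has remained open in every dimension $d\ge3$.

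Tail bounds form a second line of work. Vu (2005) used martingales to obtain sub-Gaussian estimates in a restricted range. Grote and Thäle (2018) treated the Poisson model in a ball by cumulants, again in a restricted range. Brunel (2020) proved an exponential bound for all bodies, which applies beyond a constant multiple of the worst-case expectation.

We address both questions with an idea from time series analysis. Liu and Zhang (2021) proved a Bernstein inequality without logarithmic factors for bounded transformations of heavy-tailed linear processes. They decompose a sum into martingale projections and dominate each projection by a function of the current innovation alone. At each lag they use either a second-moment bound or the trivial uniform bound, and geometric decay pays for the lags of the second kind. In our setting, caps of $K$ take the place of lags, and the probability that a cap is empty takes the place of geometric decay. The transfer needs two further ingredients: a splitting of the sample, and an $L^2$ inequality for overlapping caps that holds in every convex body.

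Section 2 states the Bernstein-type inequality and the inequality for caps. Section 3 treats the variance conjecture and laws of large numbers, and Section 4 examines sharpness. The proofs are in the appendices.

Throughout, $d\ge2$, $|A|$ is the volume of $A$, and $|K|=1$. A *cap* is a set $K\cap H$ of positive volume, where $H$ is a closed half-space. We call $K$ *smooth* if its boundary is $C^2$ with positive Gaussian curvature. Unless stated otherwise, $c,C,C_1,\dots$ are positive constants that depend only on $d$ and may change from line to line. We write $a_n\asymp b_n$ if $a_n/b_n$ is bounded away from $0$ and $\infty$ for large $n$.

## 2 Bernstein-type Inequality for Random Polytopes

Let $K(s)$, the *wet part*, be the union of all caps of volume at most $s$. Set
$$Z_n=n\,|K\setminus K_n|,\qquad W_n=n\,|K(1/n)|.$$
Bárány and Larman (1988) proved that for every $K$ and all $n\ge n_0(d)$,
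$$cW_n\le \mathbb EZ_n\le CW_n,\qquad W_n\ge c(\log n)^{d-1}.\tag{2.1}$$
A second quantity measures how far the influence of one point can spread. Let $K(x,s)$ be the union of the caps of volume at most $s$ that contain $x$, and put
$$\kappa=\sup_{x\in K,\ s>0}\frac{|K(x,s)|}{s}.\tag{2.2}$$

**Example 2.1** (Smooth bodies and simplices). If $K$ is smooth, then $W_n\asymp n^{(d-1)/(d+1)}$ and $\kappa<\infty$. If $K$ is a simplex, then $W_n\asymp(\log n)^{d-1}$. The caps of volume at most $s$ through a vertex then cover a set of volume of order $s(\log(1/s))^{d-1}$, so $\kappa=\infty$. Arguments based on bounded overlap of caps therefore cannot treat all bodies.

The classical Bernstein inequality bounds the tail of a sum of bounded independent variables by $\exp\{-x^2/(C_1\sigma^2+C_2x)\}$, where $\sigma^2$ is the variance of the sum. Our first result has the same form.

**Theorem 2.2.** *There are constants $t_0,C,C_1,C_2>0$, depending only on $d$, such that for every convex body $K$ and every $n\ge2$,*
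$$\log\mathbb E\,e^{t(Z_n-\mathbb EZ_n)}\le Ct^2W_n,\qquad 0\le t\le t_0.\tag{2.3}$$
*Consequently, for all $x>0$,*
$$\mathbb P(Z_n-\mathbb EZ_n\ge x)\le\exp\Big\{-\frac{x^2}{C_1W_n+C_2x}\Big\}.\tag{2.4}$$

*Remark 1.* Brunel (2020) bounds the probability that $Z_n$ exceeds $Cn^{(d-1)/(d+1)}+x$ by $Ce^{-cx}$. Inequality (2.4) is centered at the mean and adapts to $K$. It is informative from $x\asymp\sqrt{W_n}$ on, which is the scale of the standard deviation.

The lower tail obeys the same bound when $\kappa$ is finite.

**Theorem 2.3.** *If $\kappa<\infty$, there are $C_3,C_4>0$, depending only on $d$ and $\kappa$, such that for all $n\ge2$ and $x>0$,*
$$\mathbb P(|Z_n-\mathbb EZ_n|\ge x)\le2\exp\Big\{-\frac{x^2}{C_3W_n+C_4x}\Big\}.\tag{2.5}$$
*Every smooth convex body has $\kappa<\infty$.*

*Remark 2.* For smooth $K$, Vu (2005) bounds $\mathbb P(|Z_n-\mathbb EZ_n|\ge\sqrt{\lambda W_n})$ by $2e^{-c\lambda}+\exp\{-cn^{(d-1)/(3d+5)}\}$ in a restricted range of $\lambda$, with $c$ depending on $K$. This is sub-Gaussian only for $\lambda$ up to order $n^{(d-1)/(3d+5)}$. Theorem 2.3 removes the remainder and gives $2e^{-c\lambda}$ for all $\lambda\le W_n\asymp n^{(d-1)/(d+1)}$. By Proposition 4.1, the order of this range cannot be increased.

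The geometric input for both theorems is the following.

**Proposition 2.4.** *There is $\Lambda\ge1$, depending only on $d$, such that every convex body $K$ has a countable family of pairs of caps $A_i\subset A_i^+$, with $|A_i^+|\le3^d|A_i|$, that satisfies the following.*

*(i) For every cap $K\cap H$ there is an index $i$ with $A_i\subset\operatorname{int}H$ and $K\cap H\subset A_i^+$.*

*(ii) For all numbers $a_i\ge0$,*
$$\int_K\Big(\sum_ia_i\mathbf 1_{A_i^+}(x)\Big)^2dx\le\Lambda\sum_ia_i^2|A_i|.\tag{2.6}$$

*(iii) For every set $S$ of indices, $\sum_{i\in S}|A_i|\le\Lambda\,\big|\bigcup_{i\in S}A_i\big|$.*

*Remark 3.* Part (i) is a version, for all scales at once, of the economic cap covering of Ewald, Larman and Rogers (1970) and Bárány and Larman (1988). We construct it in the dual cone. Volume relations between caps and their duals were also used by Arya et al. (2022). The new assertion is (ii): the caps may overlap without bound, yet their indicators satisfy a Bessel inequality. Its proof combines Plancherel's theorem with the contour rotation of Fejér and Riesz (1921).

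## 3 Fluctuations in Arbitrary Convex Bodies

The results of this section need no assumption on the boundary of $K$.

### 3.1 Variance of the Volume and the Face Numbers

Bárány and Reitzner (2010) proved that for every $K$, every $0\le\ell\le d-1$ and all large $n$,
$$\operatorname{Var}|K_n|\ge c\,n^{-2}W_n,\qquad \operatorname{Var}f_\ell(K_n)\ge c\,W_n.\tag{3.1}$$
The next theorem proves their conjecture that these bounds have the correct order.

**Theorem 3.1.** *For every convex body $K\subset\mathbb R^d$ of volume one, every $0\le\ell\le d-1$ and every $n\ge4d+2$,*
$$\operatorname{Var}|K_n|\le C\,n^{-2}W_n,\qquad \operatorname{Var}f_\ell(K_n)\le C\,W_n,\tag{3.2}$$
*where $C$ depends only on $d$.*

Bárány (1989) showed that $\mathbb Ef_\ell(K_n)\asymp W_n$ for every $K$. Together with (2.1), (3.1) and (3.2), this gives
$$\operatorname{Var}Z_n\asymp\mathbb EZ_n\asymp\operatorname{Var}f_\ell(K_n)\asymp\mathbb Ef_\ell(K_n)\asymp W_n.$$
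Thus, as for a Poisson variable, the variance always has the order of the mean. The known orders for smooth bodies, polytopes and planar bodies are special cases.

### 3.2 Laws of Large Numbers

Strong laws for the missed volume were obtained by Reitzner (2003) for smooth bodies, by Bárány and Reitzner (2010) for polytopes, and by Bárány and Steiger (2013) in the plane. Theorem 3.1 gives the remaining cases. Here all the $K_n$ are built from one infinite sequence $X_1,X_2,\dots$.

**Theorem 3.2.** *For every convex body $K$ and every $0\le\ell\le d-1$,*
$$\frac{|K\setminus K_n|}{\mathbb E|K\setminus K_n|}\to1\qquad\text{and}\qquad\frac{f_\ell(K_n)}{\mathbb Ef_\ell(K_n)}\to1$$
*in $L^2$. If $d\ge3$, the first convergence also holds almost surely.*

In statistical terms, the loss of the convex hull as an estimator of $K$ is asymptotically equal to its risk, whatever the shape of $K$.

## 4 Sharpness of the Bounds

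By (3.1), the factor $W_n$ in (2.3) cannot be replaced by one of smaller order for any $K$. The other features of Section 2 are also needed.

**Proposition 4.1.** *(i) For every $K$ and every $x$ with $\mathbb EZ_n\le x\le n/4$,*
$$\mathbb P(Z_n-\mathbb EZ_n\ge x)\ge e^{-4x}.$$
*(ii) If $K$ is a simplex, then $\mathbb P(Z_n\le\mathbb EZ_n/2)\ge n^{-d(d+1)}$ for all large $n$.*

Part (i) matches (2.4) up to the constant in the exponent, so the tail stops being sub-Gaussian at $x\asymp W_n$. For $d\ge3$, the probability in (ii) is much larger than $\exp\{-c(\log n)^{d-1}\}$ for every $c>0$. Hence (2.5) fails in a simplex, and Theorem 2.2 cannot be made two-sided for all bodies.

## 5 Concluding Remarks

We have proved a Bernstein-type inequality for random polytopes in arbitrary convex bodies and determined the order of the variance of the volume and of all face numbers. The shape of the body enters these results only through the volume of its wet part. We have not obtained exponential bounds for the face numbers, nor a central limit theorem for arbitrary bodies in dimension $d\ge3$. The latter appears to need a uniformly integrable form of (2.6).

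## Appendix A. Proofs of Results in Section 2

Write $\hat x=(x,1)\in\mathbb R^{d+1}$, and identify $\xi\in\mathbb R^{d+1}$ with the affine function $\xi(x)=\langle\xi,\hat x\rangle$. Let $\Gamma=\{\xi:\min_K\xi>0\}$, an open cone.

**Lemma A.1.** *Let $f$ be a bounded real measurable function with compact support in $\Gamma$. Then*
$$\int_K\int_0^\infty\Big(\int e^{-s\xi(x)}f(\xi)\,d\xi\Big)^2s^d\,ds\,dx\le(2\pi)^{d+1}\int f(\xi)^2\,d\xi.$$

*Proof.* By mollification and Fatou's lemma, we may assume that $f$ is smooth. Fix $x\in K$ and consider the entire function $g(z)=\int e^{-z\xi(x)}f(\xi)\,d\xi$. We have $\xi(x)>0$ on the support of $f$. Repeated integration by parts in the last coordinate of $\xi$ therefore gives $g(z)=O(|z|^{-k})$ on $\operatorname{Re}z\ge0$, for every $k$.

Cauchy's theorem in the first quadrant, applied to $z^dg(z)^2$, yields
$$\int_0^\infty g(s)^2s^d\,ds=\mathrm i^{d+1}\int_0^\infty g(\mathrm is)^2s^d\,ds\le\int_0^\infty|\widehat f(s\hat x)|^2s^d\,ds,$$
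where $\widehat f(y)=\int e^{-\mathrm i\langle y,\xi\rangle}f(\xi)\,d\xi$. The map $(s,x)\mapsto s\hat x$ is injective and has Jacobian $s^d$. After integration over $x\in K$, the right side is at most $\int_{\mathbb R^{d+1}}|\widehat f|^2=(2\pi)^{d+1}\int f^2$. ∎

*Proof of Proposition 2.4.* Let $\mathcal H$ be the set of affine functions $h$ with $\min_Kh=0$. Level sets below are taken inside $K$. For $u\ge1/2$, the homothety of ratio $1/(2u)$ centered at a minimizer of $h$ maps $\{h\le u\}$ into $\{h\le1/2\}$. Hence
$$|\{h\le u\}|\le(2u)^d\,|\{h\le1/2\}|.\tag{A.1}$$

For $h\in\mathcal H$, put $\xi=1+h$ and
$$B(h)=\{\zeta\in\mathbb R^{d+1}:|\zeta-\xi|<\xi/10\text{ on }K\}.$$
This set is open, bounded and symmetric about $\xi$, and its closure lies in $\Gamma$. Choose a maximal family $(h_i)$ in $\mathcal H$ for which the sets $B_i=B(h_i)$ are pairwise disjoint. The family is countable. Define
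$$\xi_i=1+h_i,\qquad A_i=\{h_i\le1/2\},\qquad A_i^+=\{h_i\le3/2\}.$$
By (A.1), $|A_i^+|\le3^d|A_i|$.

(i) If $K\cap H$ is a cap, then $H=\{x\in\mathbb R^d:h(x)\le1\}$ for some $h\in\mathcal H$. By maximality, $B(h)$ meets some $B_i$, so $\frac9{11}\xi_i\le\xi\le\frac{11}9\xi_i$ on $K$. On $A_i$ this gives $\xi\le11/6$, and thus $h<1$. On $K\cap H$ it gives $\xi_i\le22/9$, and thus $h_i\le3/2$.

(ii) We first bound $|B_i|$ from below. Consider the convex body
$$D_i=\{s\hat x:x\in K,\ s\ge0,\ s\xi_i(x)\le1\}\subset\mathbb R^{d+1}.$$
By (A.1),
$$|D_i|=\frac1{d+1}\int_K\xi_i^{-(d+1)}\,dx=\int_1^\infty\frac{|\{\xi_i\le u\}|}{u^{d+2}}\,du\le2^d|A_i|.$$
Let $P_i=D_i-D_i$, with polar body $P_i^\circ$. We use two classical facts (Schneider, 2014). The Rogers–Shephard inequality gives $|P_i|\le C|D_i|$. Since $P_i$ is symmetric, John's theorem gives $|P_i||P_i^\circ|\ge c$.

The body $P_i$ contains $\pm\hat x/\xi_i(x)$ for all $x\in K$, so every $\zeta\in P_i^\circ$ satisfies $|\zeta|\le\xi_i$ on $K$. Therefore $B_i\supset\xi_i+\frac1{11}P_i^\circ$, and
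$$1/|B_i|\le C|A_i|.\tag{A.2}$$

By monotone convergence, we may assume that only finitely many $a_i$ are nonzero. Take $f=\sum_ia_i\mathbf 1_{B_i}/|B_i|$. Disjointness and (A.2) give $\int f^2\le C\sum_ia_i^2|A_i|$. Since $\xi_i$ is the centroid of $B_i$, Jensen's inequality gives, for $x\in K$ and $0<s\le1$,
$$\int e^{-s\zeta(x)}f(\zeta)\,d\zeta\ge\sum_ia_ie^{-s\xi_i(x)}\ge e^{-5/2}\sum_ia_i\mathbf 1_{A_i^+}(x).$$
Inserting this in Lemma A.1 proves (2.6).

(iii) For finite $S$, the Cauchy–Schwarz inequality and (2.6) give
$$\Big(\sum_{i\in S}|A_i|\Big)^2\le\Big|\bigcup_{i\in S}A_i\Big|\int_K\Big(\sum_{i\in S}\mathbf 1_{A_i}\Big)^2dx\le\Lambda\Big|\bigcup_{i\in S}A_i\Big|\sum_{i\in S}|A_i|.$$
Infinite $S$ follows by passing to the limit. ∎

From now on, fix this family of caps and write $v_i=n|A_i|$.

**Lemma A.2.** *For $a>0$ and $k\ge1$, we have $\sum_iv_i^ke^{-av_i}\le C_{a,k}W_n$, where $C_{a,k}$ depends only on $a$, $k$ and $d$.*

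*Proof.* We first show that
$$|K(2s)|\le C|K(s)|\qquad\text{for all }s>0.\tag{A.3}$$
Let $s_0=1/\max(n_0,4)$. For $s>s_0$, (A.3) follows from $|K(s)|\ge s_0$. For $s\le s_0$, take $N=\lceil1/s\rceil$. Each point of $K(2s)$ lies outside $K_N$ with probability at least $(1-2s)^N\ge e^{-8}$. By (2.1),
$$e^{-8}|K(2s)|\le\mathbb E|K\setminus K_N|\le C|K(1/N)|\le C|K(s)|.$$

Proposition 2.4(iii) and (A.3) now give, for integers $r\ge0$,
$$\sum_{i:\,v_i\le2^r}v_i\le\Lambda n|K(2^r/n)|\le\Lambda C^rW_n.$$
Summing over dyadic ranges of $v_i$, we obtain
$$\sum_iv_i^ke^{-av_i}\le\Lambda W_n\Big(1+\sum_{r\ge1}C^r2^{r(k-1)}e^{-a2^{r-1}}\Big),$$
and the series converges. ∎

*Proof of Theorem 2.2.* **Step 1: splitting the sample.** Let $\mathcal X$ consist of the first $\lfloor n/2\rfloor$ points and $\mathcal X'$ of the others. Each part has at least $n/3$ points. Put
$$R=Z_n-\mathbb E[Z_n\mid\mathcal X],\qquad R'=Z_n-\mathbb E[Z_n\mid\mathcal X'].$$
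By independence, $Z_n-\mathbb EZ_n=R+\mathbb E[R'\mid\mathcal X]$. The Cauchy–Schwarz and Jensen inequalities give, for all real $t$,
$$\mathbb Ee^{t(Z_n-\mathbb EZ_n)}\le\big(\mathbb Ee^{2tR}\;\mathbb Ee^{2tR'}\big)^{1/2}.\tag{A.4}$$
By exchangeability, it suffices to prove
$$\log\mathbb Ee^{tR}\le Ct^2W_n\tag{A.5}$$
for small $t>0$ whenever $\mathcal X=(X_1,\dots,X_m)$ with $n/3\le m<n$. We write $|t|$ below because the argument will be reused for $t<0$.

**Step 2: truncation.** Let $a=1/(6\Lambda)$, fix $b>0$ with $9^d\Lambda b^2\le a$, and assume $0<|t|\le3^{-d}a$. Call $i$ *small* if $v_i\le b/|t|$ and *large* otherwise. Let $\mathcal E$ be the set of indices $i$ for which $A_i$ contains no point of $\mathcal X$. Define
$$U=\bigcup_{i\in\mathcal E\text{ large}}A_i^+,\qquad w(x)=3^d\sum_{i\in\mathcal E\text{ small}}v_i\mathbf 1_{A_i^+}(x).$$
Both depend on $\mathcal X$ only. Write $Z_n=Y'+Y$, where
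$$Y'=n|U\setminus K_n|,\qquad Y=n|(K\setminus U)\setminus K_n|.$$
For $Y'$ we use the trivial bound $0\le Y'\le n|U|$, which gives
$$\big|Y'-\mathbb E[Y'\mid\mathcal X]\big|\le3^d\sum_{i\in\mathcal E\text{ large}}v_i.\tag{A.6}$$

**Step 3: projections.** Let $\mathcal F_j=\sigma(X_1,\dots,X_j)$. Then
$$Y-\mathbb E[Y\mid\mathcal X]=\sum_{j=m+1}^nL_j,\qquad L_j=\mathbb E[Y\mid\mathcal F_j]-\mathbb E[Y\mid\mathcal F_{j-1}].$$
Fix $j>m$. Let $Q_j$ be the convex hull of all the points except $X_j$, and put $Y_j=n|(K\setminus U)\setminus Q_j|$. We claim that
$$0\le Y_j-Y\le w(X_j).\tag{A.7}$$

Let $y\in K_n\setminus Q_j$ be an interior point of $K$. Choose a closed half-space $H$ that contains $y$ and is disjoint from $Q_j$. Since $y\in K_n$, we have $X_j\in H$. Proposition 2.4(i) provides an index $i\in\mathcal E$ with $y,X_j\in A_i^+$. If $y\notin U$, this index is small. Up to a null set, $(K_n\setminus Q_j)\setminus U$ is therefore covered by the caps $A_i^+$ that contain $X_j$ and have $i\in\mathcal E$ small. This proves (A.7).

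Put $\Delta_j=\mathbb E[Y_j-Y\mid\mathcal F_j]$, so that $0\le\Delta_j\le w(X_j)$. Since $Y_j$ does not involve $X_j$, we have $L_j=\mathbb E[\Delta_j\mid\mathcal F_{j-1}]-\Delta_j$. For $t>0$,
$$-t\Delta_j\le1.\tag{A.8}$$
Using $e^u\le1+u+u^2$ for $u\le1$, and then $1+u\le e^u$, we obtain
$$\mathbb E[e^{tL_j}\mid\mathcal F_{j-1}]\le\exp\big\{t^2\,\mathbb E[\Delta_j^2\mid\mathcal F_{j-1}]\big\}\le\exp\Big\{t^2\int_Kw^2\,dx\Big\}.$$
The last bound depends on $\mathcal X$ only, so it can be iterated over $j$. By (2.6),
$$n\int_Kw^2\,dx\le9^d\Lambda\sum_{i\in\mathcal E\text{ small}}v_i^3.$$
Combining this with (A.6) gives
$$\mathbb E[e^{tR}\mid\mathcal X]\le\exp\Big\{\sum_{i\in\mathcal E}\beta_i\Big\},\qquad
\beta_i=\begin{cases}9^d\Lambda t^2v_i^3,&i\text{ small},\\ 3^d|t|v_i,&i\text{ large}.\end{cases}\tag{A.9}$$
The choices in Step 2 ensure that in both cases
$$\beta_i\le av_i\qquad\text{and}\qquad\beta_i\le t^2\big(9^d\Lambda v_i^3+3^db^{-1}v_i^2\big).\tag{A.10}$$

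**Step 4: averaging over $\mathcal X$.** By Proposition 2.4(iii) and $m\ge n/3$, every finite set $S$ of indices satisfies
$$\mathbb P(S\subset\mathcal E)\le\exp\Big\{-m\Big|\bigcup_{i\in S}A_i\Big|\Big\}\le\prod_{i\in S}e^{-2av_i}.$$
Write the right side of (A.9) as $\prod_i\big(1+(e^{\beta_i}-1)\mathbf 1\{i\in\mathcal E\}\big)$ and expand it into a sum of nonnegative terms indexed by finite sets $S$. Taking expectations gives
$$\mathbb Ee^{tR}\le\prod_i\big(1+(e^{\beta_i}-1)e^{-2av_i}\big)\le\exp\Big\{\sum_i\beta_ie^{-av_i}\Big\}.$$
The last step uses $e^{\beta_i}-1\le\beta_ie^{av_i}$. The second bound in (A.10) and Lemma A.2 now yield (A.5), and (2.3) follows from (A.4).

Markov's inequality with $t=\min\{x/(2CW_n),t_0\}$ gives (2.4) with $C_1=4C$ and $C_2=2/t_0$. ∎

*Proof of Theorem 2.3.* The sign of $t$ was used above only in (A.8). Suppose that $\kappa<\infty$, and decrease $b$ so that also $9^d\Lambda\kappa b\le1$.

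Fix $x\in K$. If $i$ is small and $x\in A_i^+$, then $A_i\subset K(x,s)$ with $s=3^db/(n|t|)$. By Proposition 2.4(iii) and (2.2),
$$w(x)\le3^d\Lambda n|K(x,s)|\le9^d\Lambda\kappa b/|t|\le1/|t|.$$
Thus (A.8) holds for both signs of $t$. The rest of the proof is unchanged, with constants that also depend on $\kappa$. This proves (2.5).

Now let $K$ be smooth, and allow the constants in the rest of this proof to depend on $K$. By Blaschke's rolling theorems (Schneider, 2014), there are $0<r_1\le r_2$ such that every boundary point lies both on a ball of radius $r_1$ contained in $K$ and on a ball of radius $r_2$ containing $K$.

Consider a cap of height $\delta$. The inner ball shows that its volume is at least $c\min(\delta,r_1)^{(d+1)/2}$. The outer ball shows that its diameter is at most $2\sqrt{2r_2\delta}$. All its points are within distance $\delta$ of $\partial K$.

Hence, for $s$ below some $s_1(K)>0$, the set $K(x,s)$ lies in a ball $B$ of radius $Cs^{1/(d+1)}$ centered at $x$, and within distance $Cs^{2/(d+1)}$ of $\partial K$. The part of a convex body within distance $\delta$ of its boundary has volume at most $\delta$ times its surface area. Applying this to $K\cap B$, whose surface area is at most that of $B$, gives
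$$|K(x,s)|\le Cs^{2/(d+1)}s^{(d-1)/(d+1)}=Cs.$$
For $s\ge s_1$ we have $|K(x,s)|\le1\le s/s_1$. Therefore $\kappa<\infty$. ∎

## Appendix B. Proofs of Results in Section 3

*Proof of Theorem 3.1.* Since $Z_n$ is bounded, dividing (2.3) by $t^2$ and letting $t\downarrow0$ gives $\operatorname{Var}Z_n\le CW_n$. This is the first bound in (3.2).

For the face numbers we follow Reitzner (2003, 2005a) in starting from the inequality of Efron and Stein (1981):
$$\operatorname{Var}f_\ell(K_n)\le n\,\mathbb E\big(f_\ell(K_n)-f_\ell(K_{n-1})\big)^2.$$
Almost surely the points are in general position and interior to $K$, so $K_{n-1}$ is a simplicial $d$-polytope. Let $F$ be the number of its facets visible from $X_n$.

Every face destroyed by adding $X_n$ is a face of a visible facet. Every face created is the convex hull of $X_n$ and a possibly empty face of a visible facet. Each facet has $2^d$ faces, counting itself and the empty face. Hence
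$$|f_\ell(K_n)-f_\ell(K_{n-1})|\le2^dF.$$

Let $N_i$ be the number of points among $X_1,\dots,X_{n-1}$ in $A_i^+$, and let $I_i$ be the indicator that none of them lies in $A_i$. A visible facet determines a closed half-space that contains $X_n$ and the $d$ vertices of the facet, and whose interior contains none of $X_1,\dots,X_{n-1}$. By Proposition 2.4(i),
$$F\le\sum_i\binom{N_i}{d}I_i\,\mathbf 1_{A_i^+}(X_n).$$
We integrate over $X_n$ first and apply (2.6) to obtain
$$n\,\mathbb EF^2\le\Lambda\sum_iv_i\,\mathbb E\Big[\binom{N_i}{d}^2I_i\Big].$$

Classifying pairs of $d$-element sets by their union gives $\binom Nd^2\le16^d\sum_{k=d}^{2d}\binom Nk$. For $k\le2d$ and $n\ge4d+2$,
$$\mathbb E\Big[\binom{N_i}{k}I_i\Big]\le\binom{n-1}{k}|A_i^+|^k(1-|A_i|)^{n-1-k}\le(3^dv_i)^ke^{-v_i/2}.$$
Lemma A.2 now gives $n\,\mathbb EF^2\le CW_n$, which proves the second bound. ∎

*Proof of Theorem 3.2.* By Theorem 3.1, (2.1) and $\mathbb Ef_\ell(K_n)\asymp W_n$, both ratios have variance $O(1/W_n)=O((\log n)^{-(d-1)})$. This proves convergence in $L^2$.

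Let $d\ge3$ and $\mu_n=\mathbb E|K\setminus K_n|$. The argument for (A.7) shows that, up to a null set, $K_{n+1}\setminus K_n$ is covered by the caps $A_i^+$ that contain $X_{n+1}$ and for which $A_i$ misses $X_1,\dots,X_n$. By Lemma A.2 and (2.1), for $n\ge n_0$,
$$0\le\mu_n-\mu_{n+1}\le\sum_i|A_i^+|^2e^{-v_i}\le Cn^{-2}W_n\le C\mu_n/n.\tag{B.1}$$

Fix $\varepsilon>0$ and put $m_k=\lceil(1+\varepsilon)^k\rceil$. The variances along this sequence are $O(k^{-(d-1)})$, which is summable. Chebyshev's inequality and the Borel–Cantelli lemma give $|K\setminus K_{m_k}|/\mu_{m_k}\to1$ almost surely.

By (B.1), $\liminf_k\mu_{m_{k+1}}/\mu_{m_k}\ge(1+\varepsilon)^{-C}$. Both $|K\setminus K_n|$ and $\mu_n$ are nonincreasing in $n$. Hence, almost surely, all limit points of their ratio lie in $[(1+\varepsilon)^{-C},(1+\varepsilon)^C]$. Letting $\varepsilon\to0$ along a sequence completes the proof. ∎

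## Appendix C. Proofs of Results in Section 4

*Proof of Proposition 4.1.* (i) Choose a cap of volume $2x/n\le1/2$. It contains no sample point with probability $(1-2x/n)^n\ge e^{-4x}$. On that event, $Z_n\ge2x\ge\mathbb EZ_n+x$.

(ii) Consider the event that, for $k=1,\dots,d+1$, the $k$th barycentric coordinate of $X_k$ is at least $1-1/n$. It has probability $n^{-d(d+1)}$.

On this event, Gershgorin's theorem shows that every eigenvalue of the matrix of barycentric coordinates of $X_1,\dots,X_{d+1}$ has modulus at least $1-2/n$. The absolute determinant of this matrix is the volume of their convex hull. Therefore $|K_n|\ge(1-2/n)^{d+1}$ and $Z_n\le2(d+1)$. By (2.1), this is at most $\mathbb EZ_n/2$ for all large $n$. ∎
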